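\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Img}{Im}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\hM}{\widehat{\mathcal M}}
\newcommand{\cL}{\mathcal L}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Z}{\mathbb Z}

\newcounter{sect}
\newcommand{\sect}{\par\bigskip\refstepcounter{sect}\noindent{\bf\thesect.}\ }
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
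\newtheorem{example}{Example}
\renewcommand{\thetheorem}{\thesect}
\renewcommand{\thelemma}{\thesect}
\renewcommand{\theproposition}{\thesect}
\renewcommand{\thecorollary}{\thesect}

\title{Marked quivers and the Auslander--Reiten\\ translation of tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

We prove that over a tame algebra the Auslander--Reiten translation changes
the length of the socle of an indecomposable module by a bounded amount
(Theorem~7). The proof alternates two operations: a reduction resembling
Roiter's contraction of a
subquiver to a marked vertex~[1], and the Fourier transform over a finite
field.

It follows that modules over a tame self-injective algebra have complexity
at most two (Theorem~8). This was stated by Rickard~[2], but his proof has a
gap, see~[3]. We also obtain Brenner's conjecture~[4] on the number of middle
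terms of an almost split sequence (Theorem~9), and the list of shapes of
regular components of tame algebras (Theorem~10). Earlier work and the origin
of the methods are discussed in the Appendix.

Algebras and modules are finite dimensional, modules are left modules, and
maps are written on the left. Subalgebras contain the unit. For
Auslander--Reiten theory we refer to~[5].

\sect Let $A$ be an algebra over an algebraically closed field $k$. It is
{\it tame} if, in each dimension, all but finitely many indecomposable modules
lie, up to isomorphism, in finitely many algebraic families parametrized by
open subsets of the affine line. Finite type is included. An algebra that is
not tame is wild~[6]. Tameness is preserved by Morita equivalence and by
passage to $A^{\rm op}$. We write $\tau$ for the Auslander--Reiten
translation, and we will use the following theorem of Crawley-Boevey
[7, Theorem~D].

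\smallskip
(CB) {\it Over a tame algebra there are, in each dimension, only finitely many
isoclasses of indecomposable modules $B$ with $\tau B\not\simeq B$.}
\smallskip

Fix a simple module $S$ and put
$$\partial(M)=\dim\Ext^1(M,S)-\dim\Hom(S,M).$$
Let $B$ be indecomposable, with minimal projective presentation $P_1\to P_0$.
Then $\dim\Ext^1(B,S)$ is the multiplicity of $S$ in
$P_1/\rad P_1\simeq\soc\tau B$. So
\begin{equation}\label{tau}
\partial(B)=\dim\Hom(S,\tau B)-\dim\Hom(S,B).
\end{equation}

\begin{example}
Let $S$ be the simple projective representation of the Kronecker quiver. If
$B\not\simeq S$ is indecomposable, of dimension $a$ at the source and $b$ at
the sink, then $\partial(B)=2a-2b\in\{0,\pm2\}$. With three arrows instead of
two we get $3a-2b$, which is unbounded.
\end{example}

Let $Y_j$ be the variety of pairs consisting of an $A$-module structure on
$k^j$ and an endomorphism of this module. Theorem~7 will use tameness only
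through the next lemma, whose first part is a form of the estimate in~[8].

\begin{lemma}
Let $A$ be tame. Then

a) $\dim Y_j\le j^2+j$ for all $j$;

b) in each dimension there are only finitely many isoclasses of
indecomposables $B$ with $\partial(B)\ne0$;

c) $\dim\Ext^1(S,S)\le2$.
\end{lemma}

\begin{proof}
A module of dimension $j$ has at most $j$ indecomposable summands. So all such
modules occur in finitely many families with at most $j$ parameters. If
$\dim\End M=e$, the $\GL_j$-orbit of $M$ has dimension $j^2-e$. Hence the
module structures with this value of $e$ form a set of dimension at most
$j+j^2-e$, which gives a). Part b) follows from (CB) and~(\ref{tau}). If c)
fails, the basic algebra of $A$ maps onto the wild algebra
$k[x,y,z]/(x,y,z)^2$.
\end{proof}

\sect In Sections 2--6 the field $k$ is {\it finite}, with $q>3$ elements and
of characteristic $p$. We fix a nontrivial additive character $\psi$ of $k$,
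a character $\eta$ of $k^\times$, and an even integer $n\ge4$. Characters and
representations of groups are complex.

For a $k$-space $U$, let $\eta(U)$ be the Hermitian line obtained from the
$k^\times$-torsor $\det U\setminus\{0\}$ by means of $\eta$. It is functorial
for isomorphisms, and $g\in\GL(U)$ acts on it by $\eta(\det g)$. For
$U'\subset U$ we have naturally $\eta(U)=\eta(U')\otimes\eta(U/U')$. For a
space $V$ put
$$\cF(V)=\bigoplus_{W\subset V}\eta(V/W),$$
the orthogonal sum over all subspaces. This is a unitary representation of
$\GL(V)$. The same construction with the trivial character in place of $\eta$
gives the permutation representation on subspaces, which we denote by
$\cF_1(V)$.

Let $V'\subset V$ and $V''=V/V'$. The group
$N(V')=1+\Hom(V'',V')\subset\GL(V)$ is abelian. Therefore
$$\cF(V)=\bigoplus_{\alpha:V'\to V''}\cF(V)_\alpha ,$$
where $1+\nu$ acts on $\cF(V)_\alpha$ by $\psi(\tr\alpha\nu)$. If
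$g\in\GL(V)$ preserves $V'$ and induces $g',g''$ on $V',V''$, then $g$ maps
$\cF(V)_\alpha$ onto $\cF(V)_{g''\alpha g'^{-1}}$. Let $G_\alpha$ be the
group of those $g$ for which $g''\alpha=\alpha g'$. Choose a splitting
$V=V'\oplus V''$, write $g=(1+\nu_g)(g'\oplus g'')$, and put
$$\omega_\alpha(g)=\psi(\tr\alpha\nu_g).$$
Since $\nu_{gh}=\nu_g+g'\nu_hg''^{-1}$, this is a character of $G_\alpha$.
Its order divides~$p$.

\begin{lemma}
There is an isomorphism of representations of $G_\alpha$
$$\cF(V)_\alpha\simeq\omega_\alpha\otimes\eta(\Img\alpha)\otimes
\cF(\Ker\alpha)\otimes\cF(\Coker\alpha).$$
Let $W'\subset\Ker\alpha$ and $\Img\alpha\subset W''\subset V''$. A nonzero
vector of the line indexed by $(W',W''/\Img\alpha)$ has nonzero components
exactly at those $W\subset V$ that meet $V'$ in $W'$ and have image $W''$ in
$V''$.
\end{lemma}

\begin{proof}
The orbits of $N(V')$ on subspaces are classified by arbitrary pairs
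$W'\subset V'$, $W''\subset V''$. The stabilizer of a point of such an orbit
consists of all $1+\nu$ with $\nu W''\subset W'$. Being unipotent, it acts
trivially on the corresponding line. So the orbit contributes to
$\cF(V)_\alpha$ if and only if $\tr\alpha\nu=0$ for all these $\nu$, that is,
if $\alpha W'=0$ and $\Img\alpha\subset W''$. In this case it contributes one
line, whose nonzero vectors have nonzero components on the whole orbit.

Taking components at the subspaces $W'\oplus W''$ now identifies
$\cF(V)_\alpha$ with the sum of the lines
$$\eta(V'/W')\otimes\eta(V''/W'')\simeq
\eta(\Img\alpha)\otimes\eta(\Ker\alpha/W')\otimes\eta(V''/W'').$$
For $g\in G_\alpha$ this identification commutes with $g'\oplus g''$, while
$1+\nu_g$ acts on $\cF(V)_\alpha$ by $\omega_\alpha(g)$.
\end{proof}

For $W$ as in the lemma we have
\begin{equation}\label{weight}
\begin{split}
2\dim W-\dim V={}&(2\dim W'-\dim\Ker\alpha)\\
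&+(2\dim(W''/\Img\alpha)-\dim\Coker\alpha).
\end{split}
\end{equation}

\sect A marked quiver~[1] carries a category at each vertex and a bifunctor at
each arrow. Consider a star with $m$ unmarked ends and with arrows directed to
the centre. Fix an object at the centre, with endomorphism algebra $\Gamma$.
The arrows then give $\Gamma$-modules $H_1,\dots,H_m$. Representations with
injective arrows amount to tuples $x=(W_1,\dots,W_m)$ of $k$-subspaces
$W_i\subset H_i$, taken up to the action of $\Gamma^\times$. The endomorphism
algebra of $x$ is
$$\Gamma_x=\{\gamma\in\Gamma\mid\gamma W_i\subset W_i\mbox{ for all }i\}.$$
We call $\sum_i(2\dim W_i-\dim H_i)$ the {\it weight} of $x$.

A {\it problem} $\Pi=(\Gamma;H_1,\dots,H_m;\chi,\omega)$ consists of an
algebra and modules as above, a character $\chi$ of $\Gamma^\times$ of order
prime to $p$, and a character $\omega$ of $\GL_n(\Gamma)$ of order dividing
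$p$. We restrict $\omega$ to $\Gamma^\times$ along
$\gamma\mapsto{\rm diag}(\gamma,1,\dots,1)$. Put
$$\cM(\Pi)=\chi\otimes\omega\otimes\bigotimes_i\cF(H_i),\qquad
\hM(\Pi)=\omega\otimes\bigotimes_i\cF_1(H_i^n).$$
These are representations of $\Gamma^\times$ and of $\GL_n(\Gamma)$
respectively. Each is a sum of {\it coordinate lines} $\lambda_x$, indexed by
tuples of subspaces. Let $\cM^w(\Pi)$ be the sum of the lines of weight $w$ in
$\cM(\Pi)$.

A $\Gamma^\times$-stable sum $\cM\subset\cM(\Pi)$ of coordinate lines is
{\it generic} if, for each $\lambda_x\subset\cM$ and each commutative
semisimple subalgebra $E\ne k$ of $\Gamma_x$, the group $E^\times$ acts
nontrivially on $\lambda_x$. A representation of $\GL_n(\Gamma)$ is
{\it small} if its space of invariants has dimension less than $q^{n^2/4}$.

Let $V'$ be a $\Gamma$-submodule of $V=H_1$. Lemma~2 replaces the subspace
$W_1$ by two subspaces and a new arrow $\alpha:V'\to V''$. As in
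[1, Section~2], we contract this arrow into the marked vertex. The object at
that vertex then has the endomorphism algebra
$$\Gamma_\alpha=\{\gamma\in\Gamma\mid\gamma\alpha=\alpha\gamma\},$$
and we obtain again a star, namely the problem
$$\Pi_\alpha=(\Gamma_\alpha;\ \Ker\alpha,\Coker\alpha,H_2,\dots,H_m;\
\chi\otimes\eta(\Img\alpha),\ \omega\,\omega_{\alpha^{\oplus n}}).$$
Here $\omega_{\alpha^{\oplus n}}$ is defined by $n$ copies of the chosen
splitting of $V$, so that it restricts to $\omega_\alpha$ on
$\Gamma_\alpha^\times$. The stabilizer of $\alpha^{\oplus n}$ in
$\GL_n(\Gamma)$ is $\GL_n(\Gamma_\alpha)$. By Lemma~2, the $\alpha$-eigenspace
of $\cM(\Pi)$ is $\cM(\Pi_\alpha)$, and the $\alpha^{\oplus n}$-eigenspace of
$\hM(\Pi)$ is $\hM(\Pi_\alpha)$. Weights are preserved, by~(\ref{weight}).

More generally, let $\cM\subset\cM(\Pi)$ be a sum of coordinate lines stable
under $\Gamma^\times$ and $N(V')$. Let $\hM\subset\hM(\Pi)$ be one stable
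under $\GL_n(\Gamma)$ and $N(V'^n)$. Their eigenspaces for $\alpha$ and
$\alpha^{\oplus n}$ are sums of coordinate lines
$\cM_\alpha\subset\cM(\Pi_\alpha)$ and $\hM_\alpha\subset\hM(\Pi_\alpha)$.

\begin{lemma}
a) The component in $\cM_\alpha$ of a $\Gamma^\times$-invariant of $\cM$ is
$\Gamma_\alpha^\times$-invariant.

b) If $\cM$ is generic, so is $\cM_\alpha$.

c) If $\hM$ is small, so is $\hM_\alpha$.
\end{lemma}

\begin{proof}
Part a) holds because $\Gamma^\times$ permutes the eigenspaces.

For b), let a commutative semisimple $E\subset\Gamma_\alpha$ stabilize the
tuple $y=(W',W''/\Img\alpha,W_2,\dots)$, where $\lambda_y\subset\cM_\alpha$.
An $E$-stable complement to $V'$ in $V$ gives an $E$-stable subspace $W$ that
meets $V'$ in $W'$ and has image $W''$. Put $x=(W,W_2,\dots)$. By Lemma~2,
$\lambda_y$ projects isomorphically onto $\lambda_x$. So
$\lambda_x\subset\cM$, and $E^\times$ acts on the two lines by the same
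character.

For c), the translates of $\hM_\alpha$ span a subrepresentation of $\hM$ which
is induced from $\hM_\alpha$. Apply Frobenius reciprocity.
\end{proof}

\begin{proposition}
Suppose that $\hM(\Pi)$ is small, and that $\cM^w(\Pi)$ is generic and
contains a nonzero invariant. Then $|w|\le4$.
\end{proposition}

\begin{proof}
Put $h_i=\dim H_i$. We use induction on $\sum h_i^2$. Suppose first that
$\rad\Gamma$ does not annihilate one of the modules, say $H_1$. Then
$V'=(\rad\Gamma)H_1$ is a proper nonzero submodule. Choose $\alpha$ at which
the given invariant has a nonzero component. By Lemma~3 the hypotheses hold
for $\Pi_\alpha$ and the same $w$, and $\sum h_i^2$ has decreased.

So we may assume that all $H_i$ are modules over
$\overline\Gamma=\Gamma/\rad\Gamma$. Choose $x=(W_i)$ at which the invariant
has a nonzero component, and put $w_i=\dim W_i$. The group $\Gamma_x^\times$
acts trivially on $\lambda_x$. By genericity, $\Gamma_x$ has no commutative
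semisimple subalgebra except $k$. Wedderburn's theorems then give
$\Gamma_x/\rad\Gamma_x=k$.

We claim that $\omega=1$. The $p$-group $1+\rad\Gamma$ lies in
$\Gamma_x^\times$. It acts on $\lambda_x$ by $\omega$, since $\chi$ and $\eta$
have order prime to $p$. Thus the restriction of $\omega$ to $\Gamma^\times$
factors through $\overline\Gamma{}^\times$. This is a product of general linear
groups over fields with more than three elements, so it has no character of
order $p$. Hence $\omega$ is trivial on $\Gamma^\times$. As $\Gamma$ is
semilocal, $\GL_n(\Gamma)$ is generated by $\Gamma^\times$ and the elementary
matrices, and the latter are commutators since $n\ge3$. The claim follows.

Smallness now says that $\GL_n(\overline\Gamma)$ has fewer than $q^{n^2/4}$
orbits on tuples of subspaces of the $H_i^n$. The group has at most
$q^{n^2\dim\overline\Gamma}$ elements, and $H_i^n$ has at least
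$q^{n^2h_i^2/4}$ subspaces of dimension $nh_i/2$. So the integer
$\sum h_i^2-4\dim\overline\Gamma$ is less than $1$, that is,
\begin{equation}\label{first}
\sum h_i^2\le4\dim\overline\Gamma .
\end{equation}

Over the algebraic closure of $k$, the algebra $\overline\Gamma$ becomes
$\prod_a\End(E_a)$, and $H_i$ becomes $\bigoplus_aE_a^{c_{ia}}$. Then $x$ is a
representation of an unmarked quiver, with $c_{ia}$ arrows from the vertex $i$
to the vertex $a$. Its endomorphism algebra is the scalar extension of
$\Gamma_x/\rad\Gamma$, so it is indecomposable. By Kac's theorem~[9], the Tits
form of a quiver is at most $1$ on the dimension vector of an indecomposable
representation. Here this means
\begin{equation}\label{second}
\dim\overline\Gamma+\sum w_i^2-\sum w_ih_i\le1 .
\end{equation}
From (\ref{first}) and (\ref{second}) we get $\sum(2w_i-h_i)^2\le4$. The
numbers $2w_i-h_i$ are integers with sum $w$, so $|w|\le4$.
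\end{proof}

\sect The subspace problems that come from modules have side conditions,
similar to the bonds of~[10]. Let $V_0\subset V'\subset V$ be
$\Gamma$-modules. A subspace $W\subset V$ is {\it admissible} if
$$W+V'=V,\qquad W\cap V_0=0 .$$
Admissible subspaces of $V^n$ are defined by $V_0^n\subset V'^n$. Fix an
integer $j$ and a character $\chi$ of $\Gamma^\times$ of order prime to $p$.
Let $\cM\subset\chi\otimes\cF(V)$ be the sum of the lines of the admissible
subspaces of dimension $j$. The numbers
$$t=\dim(W\cap V'),\qquad s=\dim V/(W+V_0)=\dim V'-\dim V_0-t$$
are the same for all these subspaces.

The groups $N(V')$ and $N(V_0)$ preserve $\cM$. Let $R'$ be the operator on
$\cM$ that multiplies the $\alpha$-eigenspace of $N(V')$ by $\rank\alpha$.
Define $R^0$ in the same way from $N(V_0)$. These operators are self-adjoint.
Put
$$\delta=t-s+R'-R^0 .$$

\begin{proposition}
Suppose that $\cM$ is generic, and that $\GL_n(\Gamma)$ has fewer than
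$q^{n^2/4}$ orbits on the admissible subspaces of $V^n$. Then
$\|\delta f\|\le4\|f\|$ for every $\Gamma^\times$-invariant $f\in\cM$.
\end{proposition}

\begin{proof}
Let $\hM$ be the permutation representation on the admissible subspaces of
$V^n$. It is small. We contract twice, starting from $(\Gamma;V;\chi,1)$.

First take $\alpha:V'\to V/V'$, and put $K=\Ker\alpha$, $K_0=K\cap V_0$. The
lines of $\cM_\alpha$ correspond to the subspaces $W'\subset K$ of dimension
$t$ with $W'\cap K_0=0$; the subspace of $\Coker\alpha$ is the whole space.
Next use the $\Gamma_\alpha$-submodule $K_0\subset K$, and take
$\beta:K_0\to K/K_0$. The lines of the resulting space $\cM_{\alpha\beta}$
correspond to all subspaces of $\Coker\beta$ of dimension $t-\rank\beta$; the
subspace of $\Ker\beta$ is zero. The same description holds for
$\hM_{\alpha\beta}$, with no restriction on dimension.

The two fixed subspaces contribute a character of order prime to $p$ to
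$\cM_{\alpha\beta}$, and the trivial character to $\hM_{\alpha\beta}$. Thus
$\cM_{\alpha\beta}=\cM^w(\Pi')$ and $\hM_{\alpha\beta}=\hM(\Pi')$ for a
problem $\Pi'$ with the single module $\Coker\beta$, where
\begin{align*}
w&=2(t-\rank\beta)-\dim\Coker\beta\\
 &=2t-\dim V'+\rank\alpha+\dim\Ker\beta .
\end{align*}
We have $\cM=\bigoplus\cM_{\alpha\beta}$. By Lemma~3 and Proposition~3,
$|w|\le4$ whenever $f$ has a nonzero component in $\cM_{\alpha\beta}$. Since
$\delta$ is self-adjoint, it remains to show that $\delta$ acts on
$\cM_{\alpha\beta}$ by the scalar $w$.

Clearly $R'$ acts by $\rank\alpha$. Suppose that a vector of
$\cM_{\alpha\beta}$ has a nonzero component in the $\theta$-eigenspace of
$N(V_0)$, where $\theta:V_0\to V/V_0$. We find $\rank\theta$ from two
subgroups of $N(V_0)$.

If $\nu\in\Hom(V/V',V_0)$, then $1+\nu$ also lies in $N(V')$, and it acts on
$\cM_{\alpha\beta}$ by $\psi(\tr\alpha\nu)$. So the composition of $\theta$
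with $V/V_0\to V/V'$ is $\alpha|_{V_0}$. In particular $\Ker\theta\subset K_0$.

If $\nu\in\Hom(V/V_0,K_0)$, then $\alpha\nu=0$. Hence $g=1+\nu$ lies in
$G_\alpha$, acts trivially on $V/V'$, and has $\omega_\alpha(g)=1$. By
Lemma~2 it acts on $\cM_\alpha$ through $g|_K\in N(K_0)$, and therefore on
$\cM_{\alpha\beta}$ by $\psi(\tr(\beta\,\nu|_K))$. So $\theta|_{K_0}$ is the
composition of $\beta$ with the inclusion $K/K_0\subset V/V_0$.

Thus $\Ker\theta=\Ker\beta$. It follows that $R^0$ acts on
$\cM_{\alpha\beta}$ by $\dim V_0-\dim\Ker\beta$, and $\delta$ acts by $w$.
\end{proof}

\sect Let $A$ be given over the finite field $k$ by a quiver and an admissible
ideal, and let $(\rad A)^\ell=0$. Let $S$ be the simple module of a vertex,
$e$ the idempotent of that vertex, and $\fm$ the annihilator of $S$. Thus
$A/\fm=k$, $1-e\in\fm$ and $\fm e=(\rad A)e$. We define $\partial$ as in
Section~1.

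Let $P$ be a projective module, $F_i=(\rad A)^iP$, and let $\cL(P)$ be the set
of submodules of $F_1$. Two members $L,L_1$ of $\cL(P)$ are conjugate under
$\Aut P$ if and only if $P/L\simeq P/L_1$. For $L\in\cL(P)$ and $i\ge1$ put
$$Z_i=\{v\in eF_i\mid\fm v\subset L\}.$$
Since $\fm eF_i\subset F_{i+1}$, this space depends only on $L\cap F_{i+1}$.

Fix $i$ with $1\le i<\ell$, and define the submodules
$$L^-=\fm L+(L\cap F_{i+1}),\qquad L^+=L+Z_i .$$
The {\it $i$-block} of $L$ is the set of members of $\cL(P)$ that give the
same pair $(L^-,L^+)$. The group $\Aut P$ permutes the $i$-blocks. The module
$V=L^+/L^-$ is annihilated by $\fm$, so all its subspaces are submodules. Let
$W$, $V'$, $V_0$ be the images of $L$, $Z_i$, $Z_{i+1}$ in $V$. As
$L\cap F_{i+1}=L^-\cap F_{i+1}$, the subspaces $V'$ and $V_0$ depend only on
the block. They are stable under the algebra
$$\Gamma=\{\gamma\in\End P\mid\gamma L^-\subset L^-,\ \gamma L^+\subset L^+\}.$$
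Thus $(P,L^-,L^+)$ is the object that we place at the marked vertex.

\begin{lemma}
The map $L_1\mapsto L_1/L^-$ is a bijection from the $i$-block of $L$ to the
set of admissible subspaces of $V$.
\end{lemma}

\begin{proof}
The subspace $W$ is admissible, because $L+Z_i=L^+$ and
$L\cap Z_{i+1}\subset L^-$. The same applies to every member of the block.

Conversely, let $L_1/L^-$ be admissible, and let $v\in L_1\cap F_{i+1}$. Then
$(1-e)v\in L^-$ and $ev\in L_1\cap Z_{i+1}\subset L^-$. So
$L_1\cap F_{i+1}=L\cap F_{i+1}$, and $L_1$ defines the same space $Z_i$ as
$L$. Admissibility gives $L_1+Z_i=L^+$. Since $\fm Z_i\subset L\cap F_{i+1}$,
we also have
$$\fm L_1+(L_1\cap F_{i+1})=\fm L^++(L\cap F_{i+1})=L^- .$$
So $L_1$ belongs to the block.
\end{proof}

Write $t_i(L)$ and $s_i(L)$ for the numbers $t$ and $s$ of Section~4. The
space $W\cap V'$ is the image of $L\cap F_i$. Therefore
$$t_i(L)=\dim\frac{\fm L+(L\cap F_i)}{\fm L+(L\cap F_{i+1})},\qquad
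s_i(L)=\dim\frac{L+Z_i}{L+Z_{i+1}} .$$
Let $M=P/L$. Then $\sum t_i(L)=\dim L/\fm L=\dim\Ext^1(M,S)$ and
$\sum s_i(L)=\dim\Hom(S,\rad M)$. If $S$ is not a direct summand of $M$, we
obtain
\begin{equation}\label{sum}
\partial(M)=\sum_{i=1}^{\ell-1}\bigl(t_i(L)-s_i(L)\bigr).
\end{equation}

\begin{example}
Take the quiver with arrows $1\to2\to3$ and $1\to3$, and the simple module $S$
of the vertex $3$. Let $M$ have dimension $a$ at each vertex, with all three
maps invertible. Then $t_1-s_1=a$ and $t_2-s_2=-a$. So the separate terms of
(\ref{sum}) are unbounded even on indecomposables of a tame algebra. This is
why the operators $R'$ and $R^0$ are needed.
\end{example}

\sect We keep the notation of Section~5. A module $B$ is {\it absolutely
indecomposable} if $\End B/\rad\End B=k$.

\begin{proposition}
Let $B\not\simeq S$ be absolutely indecomposable, with projective cover $P$.
Suppose that $d=\dim B$ divides $q-1$, and that there are fewer than
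$q^{n^2/4}$ isoclasses of $A$-modules of dimension at most $n\dim P$. Then
$|\partial(B)|\le4(\ell-1)$.
\end{proposition}

\begin{proof}
Choose $\eta$ of order $d$. Consider the unitary representation
$$\mathcal H=\bigoplus_{L\in\cL(P),\ \dim P/L=d}\eta(P/L)$$
of $\Aut P$. An automorphism of $B$ has a single eigenvalue, lying in
$k^\times$, so its determinant is a $d$-th power. Hence $\mathcal H$ contains
a nonzero invariant $f$ supported on the orbit of those $L$ for which
$P/L\simeq B$.

a) Fix $i$. Then $\mathcal H$ is an orthogonal sum over the $i$-blocks. By
Lemma~5 each summand is a space $\cM$ as in Section~4, with $\chi$ given by
$\eta(P/L^+)$. We check the hypotheses of Proposition~4.

Let $E\ne k$ be a commutative semisimple subalgebra of $\Gamma$ that preserves
$L$, where $\dim P/L=d$. Let the field $k'$ be a direct factor of $E$, with
unit $\varepsilon$. Since $L\subset\rad P$, we have $\varepsilon(P/L)\ne0$,
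and similarly for the other factors. So $d'=\dim_{k'}\varepsilon(P/L)$
satisfies $0<d'<d$. An element $c\in k'^\times\subset E^\times$ acts on
$\eta(P/L)$ by $\eta({\rm Norm}_{k'/k}\,c)^{d'}$. The norm is surjective, so
this character is nontrivial. Thus $\cM$ is generic.

The admissible subspaces of $V^n$ form the $i$-block of $L^n$ in $\cL(P^n)$.
If two of its members have isomorphic quotients, they are conjugate by an
automorphism of $P^n$. This automorphism preserves $(L^-)^n$ and $(L^+)^n$, so
it lies in $\GL_n(\Gamma)$. Hence there are fewer than $q^{n^2/4}$ orbits.

Summing over the $i$-blocks, we get operators $R'_i$, $R^0_i$ and
$\delta_i=t_i-s_i+R'_i-R^0_i$ on $\mathcal H$. The component of $f$ in each
block is invariant under the corresponding $\Gamma^\times$. So Proposition~4
gives $\|\delta_if\|\le4\|f\|$.

b) We have $R'_1=0$, since $V'=V$ for $i=1$, and $R^0_{\ell-1}=0$, since
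$V_0=0$ for $i=\ell-1$. We claim that $R^0_i=R'_{i+1}$ for $1\le i<\ell-1$.

Fix $L$. Use the notation of Section~5 for its $i$-block, and add a tilde for
its $(i+1)$-block. Put
$$Q=(L+Z_{i+1})/L^- .$$
On the one hand $Q=W\oplus V_0\subset V$. On the other hand
$Q=\widetilde V/(\widetilde W\cap\widetilde V')$, and $V_0$ is the image of
$\widetilde V'$. So the orbit of $L$ under $N(V_0)$ coincides with its orbit
under $N(\widetilde V')$: both consist of those $L_1$ for which $L_1/L^-$ is a
complement to $V_0$ in $Q$. For all these $L_1$ we have canonically
$$\eta(P/L_1)=\eta(V_0)\otimes\eta\bigl(P/(L+Z_{i+1})\bigr).$$
With this identification both groups act on the sum of the lines
$\eta(P/L_1)$ just by moving $L_1$, through their common quotient
$1+\Hom(Q/V_0,V_0)$. A character of this quotient is given by a map
$V_0\to Q/V_0$. Its pullback to $N(V_0)$ is given by composing this map with
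an injection, and its pullback to $N(\widetilde V')$ by composing it with a
surjection. Neither changes the rank, which proves the claim.

c) By b) and (\ref{sum}) we have $\sum_i\delta_if=\partial(B)f$. Now a) and
the triangle inequality give the assertion.
\end{proof}

The proposition does not cover dimensions divisible by $p$. For these we pass
to a nearby module. A {\it neighbour} of $B=P/L$, where $L\in\cL(P)$, is a
module $P/L_1$ with $L_1\in\cL(P)$, such that one of $L,L_1$ contains the other
with quotient isomorphic to $S$.

\begin{lemma}
If $B\not\simeq S$ is indecomposable and $q-1$ does not divide $\partial(B)$,
then $B$ has an indecomposable neighbour.
\end{lemma}

\begin{proof}
Put $a=\dim\Ext^1(B,S)$ and $b=\dim\Hom(S,B)$. There are $(q^a-1)/(q-1)$
choices of $L_1\subset L$ and $(q^b-1)/(q-1)$ choices of $L_1\supset L$.
Modulo $q-1$ these numbers are $a$ and $b$.

For $L_1\subset L$, let $c(L_1)$ be the number of $L'\supset L_1$ with
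$P/L'\simeq B$. For $L_1\supset L$, let it be the number of $L'\subset L_1$
with $P/L'\simeq B$. Let $C$ be the set of all $L'\in\cL(P)$ with
$P/L'\simeq B$ and $L/(L\cap L')\simeq S$. Comparing composition factors, we
see that the last condition is equivalent to $(L+L')/L\simeq S$. Counting $C$
by intersections and by sums gives
$$\sum_{L_1\subset L}(c(L_1)-1)=|C|=\sum_{L_1\supset L}(c(L_1)-1).$$

If $P/L_1$ is decomposable, then $L_1$ is preserved by an idempotent
$\varepsilon\ne0,1$ of $\End P$. The group of automorphisms
$1-\varepsilon+u\varepsilon$, $u\in k^\times$, permutes the submodules $L'$
counted by $c(L_1)$. It does so freely, since otherwise $\varepsilon$ would
preserve some $L'$ and $B$ would decompose. So $q-1$ divides $c(L_1)$. If all
neighbours were decomposable, we would get $a\equiv b\pmod{q-1}$.
\end{proof}

\sect From now on $k$ is again algebraically closed, of any characteristic.

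\begin{theorem}
Let $A$ be a tame algebra with $(\rad A)^\ell=0$. For every indecomposable
module $B$ and every simple module $S$,
$$|\dim\Hom(S,\tau B)-\dim\Hom(S,B)|\le4\ell .$$
\end{theorem}

\begin{proof}
We may assume that $A$ is basic. By (\ref{tau}) we have to bound
$|\partial(B)|$. Let $P$ be the projective cover of $B$, and put $d=\dim B$,
$D=\dim P$, $n=4D+2$. By Lemma~1 the following conditions hold for some
integer $c$:

1) $\dim Y_j\le j^2+j$ for $j\le nD$;

2) at most $c$ isoclasses of indecomposables of dimension at most $d+1$ have
$\partial\ne0$;

3) $\dim\Ext^1(S,S)\le2$.

\noindent
We show that, for any basic algebra with $(\rad A)^\ell=0$, these conditions
imply $|\partial(B)|\le4\ell$. For fixed $\dim A$, $\ell$, $d$, $D$, $c$, this
implication is a first-order sentence about an algebraically closed field.
Indeed, algebras and modules are given by structure constants, and dimension
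is a constructible function in a family of varieties. Such a sentence holds
in all algebraically closed fields if it holds in $\overline{\mathbb F}_p$ for
every prime $p$. So let $k=\overline{\mathbb F}_p$. By 3) we have
$|\partial(S)|\le1$, and we may assume $B\not\simeq S$.

Present $A$ by a quiver with relations. Choose a finite subfield
$\mathbb F_q$ over which the relations, the module $B$ and all the modules
counted in 2) are defined. By Burnside's lemma and 1), the number of
isoclasses of modules of dimension $j\le nD$ over $\mathbb F_q$ is at most
$$|Y_j(\mathbb F_q)|\,/\,|\GL_j(\mathbb F_q)|=O(q^j)$$
as the subfield grows. Since $nD<n^2/4$, we can enlarge $\mathbb F_q$ so that
there are fewer than $q^{n^2/4}$ isoclasses of dimension at most $nD$. We also
arrange that $q>3$, that $q-1>|\partial(B)|$, and that $q-1$ is divisible by
those of $d-1,d,d+1$ which are prime to $p$. Extension of scalars does not
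change~$\partial$.

If $p$ does not divide $d$, Proposition~6 gives the result. Suppose that $p$
divides $d$ and $\partial(B)\ne0$. By Lemma~6, $B$ has a neighbour $B'$ which
is indecomposable over $\mathbb F_q$. It has projective cover $P$, and its
dimension $d\pm1$ divides $q-1$. If $B'$ is absolutely indecomposable, then
either $B'\simeq S$ or Proposition~6 applies to it. Otherwise $B'$ splits over
$k$ into at least two non-isomorphic indecomposables, cyclically permuted by
the Frobenius map. None of them is defined over $\mathbb F_q$, so
$\partial(B')=0$ by the choice of $q$. In all cases
$|\partial(B')|\le4\ell-2$.

Finally, $B$ and $B'$ are, in some order, the terms $M',M$ of a nonsplit
sequence $0\to S\to M'\to M\to0$. By the long exact sequences and 3), each of
$\dim\Hom(S,-)$ and $\dim\Ext^1(-,S)$ takes values on $M$ and $M'$ that differ
by at most $1$. So $|\partial(B)-\partial(B')|\le2$.
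\end{proof}

Let $r$ be the number of isoclasses of simple modules, and let $\sigma(M)$ be
the length of $\soc M$.

\begin{corollary}
Let $A$ be tame and $B$ indecomposable. Then
$|\sigma(\tau B)-\sigma(B)|\le4\ell r$, and for all $j\in\Z$
$$\dim\tau^jB\le(\dim B+4\ell r|j|)\dim A .$$
\end{corollary}

\begin{proof}
The first inequality is obtained by summing over $S$. Embedding $M$ in its
injective hull gives $\dim M\le\sigma(M)\dim A$. This proves the second
inequality for $j\ge0$. For $j<0$ apply it to the dual module over
$A^{\rm op}$.
\end{proof}

\sect Let $\cdots\to P_1\to P_0$ be a minimal projective resolution of $M$.
The {\it complexity} of $M$ is the least integer $c\ge0$ such that
$\dim P_j=O(j^{c-1})$. It is infinite if no such integer exists.

\begin{theorem}
Every module over a tame self-injective algebra has complexity at most $2$.
Thus a self-injective algebra with a module of complexity at least $3$ is
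wild.
\end{theorem}

\begin{proof}
We may assume that $M$ is indecomposable and not projective. Then the same
holds for its syzygies $\Omega^jM$. Let $b_j$ be the number of indecomposable
summands of $P_j$. For $j\ge1$ the injective hull of $\Omega^jM$ is $P_{j-1}$,
so $\sigma(\Omega^jM)=b_{j-1}$. Its minimal presentation is $P_{j+1}\to P_j$,
so $\sigma(\tau\Omega^jM)=b_{j+1}$. By Corollary~7,
$|b_{j+1}-b_{j-1}|\le4\ell r$.
\end{proof}

The simple module of $k[x,y]/(x^2,y^2)$ shows that complexity $2$ occurs.

\sect The next statement is Brenner's conjecture. Summands are counted with
their multiplicities.

\begin{theorem}
Let $0\to X\to E_1\oplus\dots\oplus E_h\to Z\to0$ be an almost split sequence
over a tame algebra, with all $E_j$ indecomposable. Then $h\le5$. If $h=5$,
exactly one $E_j$ is projective-injective.
\end{theorem}

\begin{proof}
We compare dimensions in the manner of Liu~[11]. Write $|M|=\dim M$. A
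{\it fan} $(U;V_1,\dots,V_m)$ consists of indecomposable modules, with
$m\ge5$, such that $\bigoplus V_j$ is a direct summand of the target $T$ of
the minimal left almost split map $U\to T$. We call the fan {\it good} if
$\sum|V_j|\ge2|U|$ and no $V_j$ is injective. The inequality alone implies
that $U$ is not injective, since otherwise $T=U/\soc U$.

a) A fan is good if any $m-1$ of the $V_j$ have total dimension at least
$2|U|$. Indeed, if $V_1$ were injective, the irreducible map
$V_1\to\tau^{-1}U$ would be surjective. Then $|T|-|V_1|<|U|$, which
contradicts the assumption.

b) There is no good fan. Suppose that we have one, and put $U'=\tau^{-1}U$,
$V'_j=\tau^{-1}V_j$. Then $|U'|=|T|-|U|\ge|U|$, so $\sum|V_j|\le2|U'|$.
Moreover $(U';V'_1,\dots,V'_m)$ is a fan, and $|V'_j|\ge|U'|-|V_j|$. Hence any
$m-1$ of the $V'_j$ have total dimension at least $2|U'|$, and
$\sum|V'_j|\ge3|U'|$. So the new fan is good, and $|\tau^{-1}U'|\ge2|U'|$.
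By induction $|\tau^{-j}U|\ge2^{j-1}$ for all $j\ge1$, contrary to
Corollary~7.

c) Suppose that some $E_j$, say $E_1$, is projective. Then $X\to E_1$ is a
proper monomorphism, so $\sum_{j\ge2}|E_j|<|Z|$. For $j\ge2$ the irreducible
map $E_j\to Z$ is therefore a monomorphism, and $E_j$ is not injective. If at
least five of the $E_j$ are not injective, then $Z$ and their translates
$\tau^{-1}E_j$ form a fan. After omitting one translate we keep at least three
with $j\ge2$, and these have total dimension at least $3|Z|-|Z|$. This
contradicts a) and b). So $h\le5$, and if $h=5$, then $E_1$ is the unique
injective summand.

The case of an injective $E_j$ is dual. If no $E_j$ is projective or
injective, we may assume by duality that $|Z|\ge|X|$. For $h\ge5$ the fan
$(X;E_1,\dots,E_h)$ would then be good.
\end{proof}

\sect A component of the Auslander--Reiten quiver is {\it regular} if it
contains no projective and no injective module. By [12, 13], a regular
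component is either a tube $\Z A_\infty/\tau^m$ or has the form $\Z\Sigma$,
where $\Sigma$ is a connected locally finite quiver without oriented cycles.

\begin{theorem}
A regular component of a tame algebra is a tube or has the form
$\Z A_\infty^\infty$ or $\Z D_\infty$. In particular, an algebra with a
regular component $\Z A_\infty$ is wild.
\end{theorem}

\begin{proof}
Consider a regular component $\Z\Sigma$. Its $\tau$-orbits are infinite. By
(CB), the numbers $\dim\tau^jX$, $j\ge0$, are therefore unbounded for every
module $X$ in it.

Let $X_x$ be the module at the vertex $x$ of a fixed copy of $\Sigma$, and put
$f_x(j)=\dim\tau^jX_x$. Let $a_{xy}$ be the number of edges between $x$ and
$y$. The almost split sequences give
\begin{equation}\label{mesh}
f_x(j)+f_x(j+1)=\sum_ya_{xy}\,f_y(j+\epsilon_{xy}),
\end{equation}
where $\epsilon_{xy}\in\{0,1\}$ depends on the orientation. For $0<\rho<1$ the
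sums $u_x=\sum_{j\in\Z}\rho^{|j|}f_x(j)$ converge, by Corollary~7. They are
positive, and (\ref{mesh}) implies $\sum_ya_{xy}u_y\le2\rho^{-2}u_x$. Letting
$\rho\to1$, we see that the adjacency matrix of each finite subgraph of
$\Sigma$ has spectral radius at most $2$. So every finite connected subgraph
is a Dynkin or an extended Dynkin diagram. Hence $\Sigma$ is such a diagram,
or is of type $A_\infty$, $A_\infty^\infty$ or $D_\infty$.

Suppose that $\Sigma$ is finite. By (\ref{mesh}) the vectors $(f_x(j))_x$ form
an orbit of a Coxeter transformation $\Phi$. For Dynkin and extended Dynkin
diagrams, $(\Phi^g-1)^2=0$ for some $g\ge1$. So $f_x$ is an affine function on
each residue class modulo $g$. It is positive on all of $\Z$, hence bounded,
a contradiction.

Suppose that $\Sigma$ is of type $A_\infty$. Label the modules $X[i,j]$,
$i\le j$, so that the almost split sequences are
$$0\to X[i+1,j+1]\to X[i,j+1]\oplus X[i+1,j]\to X[i,j]\to0,$$
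with $X[i+1,i]=0$. After shifting the labels, no $X[i,j]$ with $i\ge0$ is
simple. Then $\Hom(S,-)$ is exact on the sequences with $i\ge0$, for every
simple $S$. By induction on $j-i$ we get
$\sigma(X[i,j])=\sum_{m=i}^j\sigma(\tau^mX)$ for $i\ge0$, where $X=X[0,0]$.
Corollary~7, applied to $X[0,j]$, gives
$$\sigma(\tau^{j+1}X)-\sigma(X)=\sigma(\tau X[0,j])-\sigma(X[0,j])\le4\ell r .$$
So the numbers $\dim\tau^jX$, $j\ge0$, are bounded, again a contradiction.
\end{proof}

All three shapes occur among group algebras of dihedral and semidihedral
$2$-groups in characteristic $2$, see~[14].

\bigskip
\noindent{\large\bf Appendix}
\smallskip

Theorem~8 was announced by Rickard in 1990~[2]. Farnsteiner~[3] recorded the
gap in the proof and established the statement for blocks of finite group
schemes, using support varieties. Bergh and Solberg~[15], and Feldvoss and
Witherspoon~[16], extended this to self-injective algebras whose cohomology
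satisfies finite generation conditions. Theorem~8 needs no such condition.

For algebras of finite type, Bautista and Brenner~[17] proved that an almost
split sequence has at most four middle terms. Their theorem was generalized by
Liu~[11] and Krause~[18], and the dimension comparisons in Section~9 are of
the kind used there. Brenner's conjecture for tame algebras was proved by
de~la~Pe\~na and Takane~[4] when the middle terms are directing, and by
Malicki, de~la~Pe\~na and Skowro\'nski~[19] for cycle-finite algebras. The
connection between the growth of $\tau$-orbits and the shape of a component is
also known, see~[13]. The new input in Sections 9 and~10 is Corollary~7. I
know of no earlier proof of Theorems 8--10 in full generality.

The general result closest to Theorem~7 is Crawley-Boevey's theorem (CB).
Proofs of its converse are given by Zhang and Xu~[20] and by Chen, Chen, Wen
and Xia~[21]. That theorem leaves finitely many exceptional modules in each
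dimension, and every infinite $\tau$-orbit consists of such modules.
Theorem~7 gives a uniform estimate for them.

Section~3 uses the language of Roiter's paper~[1], and resembles it in
absorbing part of a matrix problem
into the marking of a vertex, and in comparing the result with an unmarked
quiver. That paper notes that the objects of a tame vectroid have dimension at
most $4$. Proposition~3 is an analogue of this bound in which the dimension is
replaced by the weight. The reduction of modules to subspace problems with
side conditions goes back to~[10]. The use of duality over a finite field to
reverse arrows is due to Kac~[9]. Generic characters were used to single out
absolutely indecomposable representations by Crawley-Boevey and
Van~den~Bergh~[22] in additive form, and by Hausel, Letellier and
Rodriguez-Villegas~[23] in multiplicative form. Counting modulo $q-1$, as in
Lemma~6, is a device from Ringel's work on Hall algebras~[24].

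The constant $4\ell$ is not claimed to be optimal. I do not know whether it
can be replaced by one that is independent of the algebra.

\bigskip
\centerline{\large\bf References}

\begin{enumerate}
\itemsep0mm
\item Roiter A.V.: Representations of marked quivers, arXiv preprint,
December 2001.

\item Rickard J.: The representation type of self-injective algebras,
{\it Bull. London Math. Soc.} {\bf 22} (1990), 540--546.

\item Farnsteiner R.: Tameness and complexity of finite group schemes,
{\it Bull. London Math. Soc.} {\bf 39} (2007), 63--70.

\item de la Pe\~na J.A., Takane M.: On the number of terms in the middle of
almost split sequences over tame algebras, {\it Trans. Amer. Math. Soc.}
{\bf 351} (1999), 3857--3868.

\item Auslander M., Reiten I., Smal\o\ S.O.: Representation Theory of Artin
Algebras, Cambridge University Press, 1995.

\item Drozd Yu.A.: Tame and wild matrix problems, {\it Lecture Notes Math.}
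{\bf 832} (1980), 242--258.

\item Crawley-Boevey W.W.: On tame algebras and bocses, {\it Proc. London
Math. Soc.} {\bf 56} (1988), 451--483.

\item de la Pe\~na J.A.: On the dimension of the module-varieties of tame and
wild algebras, {\it Comm. Algebra} {\bf 19} (1991), 1795--1807.

\item Kac V.G.: Infinite root systems, representations of graphs and invariant
theory, {\it Invent. Math.} {\bf 56} (1980), 57--92.

\item Gabriel P., Nazarova L.A., Roiter A.V., Sergeichuk V.V., Vossieck D.:
Tame and wild subspace problems, {\it Ukr. Math. J.} {\bf 45} (1993),
313--352.

\item Liu S.: Almost split sequences for non-regular modules,
{\it Fund. Math.} {\bf 143} (1993), 183--190.

\item Happel D., Preiser U., Ringel C.M.: Vinberg's characterization of Dynkin
diagrams using subadditive functions with application to DTr-periodic modules,
{\it Lecture Notes Math.} {\bf 832} (1980), 280--294.

\item Zhang Y.: The structure of stable components, {\it Canad. J. Math.}
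{\bf 43} (1991), 652--672.

\item Erdmann K.: Blocks of Tame Representation Type and Related Algebras,
{\it Lecture Notes Math.} {\bf 1428} (1990).

\item Bergh P.A., Solberg \O.: Relative support varieties,
{\it Quart. J. Math.} {\bf 61} (2010), 171--182.

\item Feldvoss J., Witherspoon S.: Support varieties and representation type
of self-injective algebras, {\it Homology Homotopy Appl.} {\bf 13} (2011),
197--215.

\item Bautista R., Brenner S.: On the number of terms in the middle of an
almost split sequence, {\it Lecture Notes Math.} {\bf 903} (1981), 1--8.

\item Krause H.: On the four terms in the middle theorem for almost split
sequences, {\it Arch. Math.} {\bf 62} (1994), 501--505.

\item Malicki P., de la Pe\~na J.A., Skowro\'nski A.: On the number of terms
in the middle of almost split sequences over cycle-finite artin algebras,
{\it Cent. Eur. J. Math.} {\bf 12} (2014), 39--45.

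\item Zhang Y., Xu Y.: Algebras with homogeneous module category are tame,
arXiv:1407.7576.

\item Chen L., Chen Z., Wen Y., Xia W.: Auslander--Reiten translation and the
representation dimension of tame algebras, arXiv:2611.41684.

\item Crawley-Boevey W., Van den Bergh M.: Absolutely indecomposable
representations and Kac--Moody Lie algebras, {\it Invent. Math.} {\bf 155}
(2004), 537--559.

\item Hausel T., Letellier E., Rodriguez-Villegas F.: Arithmetic harmonic
analysis on character and quiver varieties II, {\it Adv. Math.} {\bf 234}
(2013), 85--128.

\item Ringel C.M.: Hall algebras, {\it Banach Center Publ.} {\bf 26} (1990),
433--447.
\end{enumerate}

\end{document}
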